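\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{sublemma}{}[theorem]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{slproof}{\begin{proof}[Subproof]}{\end{proof}}
\setenumerate{label=\rm(\roman*)}
\newcommand{\F}{\mathbb F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\spn}[1]{\langle #1\rangle}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\PG}{PG}
\DeclareMathOperator{\GF}{GF}

\begin{document}

\title[Frame templates]{Frame templates for highly connected matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{05B35}
\keywords{matroid structure, frame template, excluded minor, growth rate}
\maketitle

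\begin{abstract}
Let $\F$ be a finite field of characteristic $p$, and let $\cM$ be a minor-closed class of $\F$-representable matroids that omits some projective geometry over $\GF(p)$. We determine the highly connected members of $\cM$ exactly: up to duality, they are the highly connected matroids that conform to one of finitely many frame templates. This proves the frame template conjecture of Geelen, Gerards and Whittle for such classes, in its corrected $k$-connected form. We also show that finitely many excluded minors decide membership of $\cM$ for highly connected matroids, and that if $\cM$ contains the graphic matroids then its growth rate function is eventually a quadratic polynomial. The proofs do not use the Matroid Structure Theorem or well-quasi-ordering.
\end{abstract}

\section{Introduction}

Let $\F$ be a finite field of order $q$ and characteristic $p$. Throughout, $\cM$ is a minor-closed class of $\F$-representable matroids that omits $\PG(n,p)$ for some $n$. When $q=p$, every proper minor-closed class qualifies. So do the dyadic, near-regular, sixth-root-of-unity, golden-mean and $2$-regular matroids, each over a suitable $\F$.

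The detachable pairs of Brettell, Whittle and Williams~\cite{bww2,bww3} are a tool for finding the excluded minors of classes like these. Behind that programme lie two general questions. What do the members of $\cM$ look like, and do finitely many excluded minors describe them? We answer both for highly connected matroids. Call a matroid \emph{properly $k$-connected} if it is $k$-connected and has at least $2k$ elements. Templates are defined in Section~\ref{templates}.

\begin{theorem}\label{main}
There are an integer $k$ and templates $\Phi_1,\dots,\Phi_a$ and $\Psi_1,\dots,\Psi_b$ such that
\begin{enumerate}
\item $\cM$ contains every matroid that conforms to some $\Phi_i$, and the dual of every matroid that conforms to some $\Psi_j$; and
\item if $M\in\cM$ is properly $k$-connected, then $M$ conforms to some $\Phi_i$, or $M^*$ conforms to some $\Psi_j$.
\end{enumerate}
\end{theorem}

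\begin{theorem}\label{excluded}
There are an integer $k$ and a finite set $\mathcal X$ of excluded minors for $\cM$ such that a properly $k$-connected $\F$-representable matroid is in $\cM$ if and only if it has no minor in $\mathcal X$.
\end{theorem}

\begin{theorem}\label{growth}
If $\cM$ contains all graphic matroids, then there is a quadratic polynomial $P$ such that, for all large $r$, the largest simple rank-$r$ members of $\cM$ have exactly $P(r)$ elements.
\end{theorem}

Two further results come out of the proof. The first finds a restriction where the theorem of Geelen and Whittle~\cite{gw} finds a minor. The second gives the form of the highly connected near-regular and sixth-root-of-unity matroids.

\begin{theorem}\label{mader}
For each $c$ there is a constant $C$ such that every simple $M\in\cM$ with more than $Cr(M)$ elements has the cycle matroid of a $c$-connected graph as a restriction.
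\end{theorem}

\begin{theorem}\label{ternary}
There is an integer $k$ such that, if $M$ is a properly $k$-connected ternary matroid with no $F_7^-$- or $(F_7^-)^*$-minor, then $M$ or $M^*$ is signed-graphic.
\end{theorem}

Geelen, Gerards and Whittle~\cite{ggw15} introduced frame templates and announced a version of Theorem~\ref{main} for vertical connectivity, as a consequence of their Matroid Structure Theorem. No proof has been published. Grace and van Zwam~\cite{gvz} showed that the vertical version is false and proposed corrected conjectures, which later papers assume as hypotheses. For example, Clark, Grace, Oxley and van Zwam~\cite{cgoz} described the highly connected near-regular matroids on this basis. We do not treat classes containing every $\PG(n,p)$, or the variant of the conjecture that assumes only vertical connectivity and a clique minor. Our proof of Theorem~\ref{main} gives no bound on $k$.

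The main idea is that a highly connected graphic restriction can be completed to a clique without creating new small minors (Section~\ref{completing}). We do this as often as possible. In Section~\ref{free} we show, by a count in the style of Lov\'asz and Yemini~\cite{ly}, that if $M^*(K_m)$ is excluded then the process ends with an almost spanning clique. In Section~\ref{both} we show that, up to duality, $M^*(K_m)$ is indeed excluded. In Section~\ref{extract} we pass from cliques to templates, and the final section combines these results.

\section{Templates and patterns}\label{templates}

We regard each member of a finite set $V$ as a unit vector of $\F^V$.

\begin{definition}
A \emph{template} consists of finite-dimensional spaces $T$ and $H$, a linear map $\iota\colon H\to T$, a subgroup $\Gamma$ of $\F^\times$, additive subgroups $\Lambda\le T$ and $\Delta\le H^*$ closed under scaling by $\Gamma$, and subsets $Y_0,Y_1$ of $T$. A matroid \emph{conforms} to it if, for some finite set $V$ with labels $\delta_v\in\Delta$, it is represented in
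\[
(\F^V\oplus T)\Big/\Big\{\iota(x)-\sum_{v\in V}\delta_v(x)\,v : x\in H\Big\}
\]
by some distinct members of $Y_0$ together with any number of vectors
\[
\lambda,\qquad v+\lambda,\qquad u-\gamma v+\lambda,\qquad v+y,
\]
where $u,v\in V$ are distinct, $\gamma\in\Gamma$, $\lambda\in\Lambda$ and $y\in Y_1$.
\end{definition}

This is a frame template of~\cite{ggw15} written without coordinates. A basis of $T$ indexes the exceptional rows, and a basis of $H$ indexes the contracted columns. Allowing subsets of $Y_0$ only amounts to listing finitely many more templates. Our proofs first produce something less structured.

\begin{definition}
A \emph{pattern} $\Pi$ consists of a finite-dimensional space $T=W\oplus H$, a non-empty spanning subset $\Delta$ of $H^*$, and sets $Y_0,Y_1\subseteq T$ and $Y_2\subseteq\F^\times\times T$. Given labels $\delta\colon V\to\Delta$ with $|V|\ge2$, let $U(\Pi,\delta)$ be the simplification of the matroid represented in
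\[
(\F^V\oplus T)\Big/\Big\{x-\sum_{v\in V}\delta_v(x)\,v : x\in H\Big\}\cong\F^V\oplus W
\]
by all the vectors
\[
z\quad(z\in Y_0),\qquad v+z\quad(z\in Y_1),\qquad u-\gamma v-z\quad((\gamma,z)\in Y_2,\ u\ne v).
\]
We require that $0\in Y_1$, that $(1,0)\in Y_2$, and that these vectors span $\F^V\oplus W$. We also normalise so that $Y_0$ consists of pairwise non-parallel non-zero vectors, and $Y_2$ is closed under $(\gamma,z)\mapsto(\gamma^{-1},-\gamma^{-1}z)$.
\end{definition}

\begin{lemma}\label{count}
For each pattern $\Pi$ there is a quadratic polynomial $P$, with positive leading coefficient, such that every $U(\Pi,\delta)$ of rank $r$ has at most $P(r)$ elements. Equality holds when every label is used at least five times.
\end{lemma}

\begin{proof}
The rank is $|V|+\dim W$, and the listed vectors determine $|Y_2|\binom{|V|}2+|Y_1||V|+|Y_0|$ points of $\F^V\oplus T$. If every label is used five times, then each non-zero vector that we factor out has at least five non-zero coordinates in $V$. So these points remain distinct.
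\end{proof}

\begin{lemma}\label{groups}
Let $\Pi$ be a pattern, and let $\sigma$ be a sum of labels. There is a template $\Phi$ such that every $U(\Pi,\delta)$ with $\sum_v\delta_v=\sigma$ conforms to $\Phi$, and every matroid conforming to $\Phi$ is a minor of some $U(\Pi,\delta)$.
\end{lemma}

\begin{proof}
Let $G$ be the group generated by the maps $x\mapsto\gamma x+z$ with $(\gamma,z)\in Y_2$. Let $\Gamma$ be its group of multipliers and $\Lambda$ its group of translations. If $\Gamma$ is trivial, put $f=0$. Otherwise let $f\in T$ be the fixed point of a map in $G$ whose multiplier generates $\Gamma$. Then $G$ consists of the maps $x\mapsto f+\gamma(x-f)+\lambda$ with $\gamma\in\Gamma$ and $\lambda\in\Lambda$. Let $\Phi$ have these groups, the additive group $\Delta'$ generated by $\Gamma\Delta$, the sets $Y_0$ and $Y_1+f$, and the map $\iota(x)=x-\sigma(x)f$. Writing the vectors of $U(\Pi,\delta)$ in terms of $v'=v-f$ proves the first assertion.

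For the second, start from $U(\Pi,\delta)$ with a large supply of members of $V$ of each label. Unwanted members are removed by contracting them.

Contracting $u-w$ identifies $u$ with $w$ and adds their labels. This produces all sums of labels, including $0$, and parallel copies of the vectors that involve $V$. If $w$ has label $0$, then contracting $w-g(v)$ substitutes $g(v)$ for $w$ and changes nothing else. Hence we can produce $g(v)$ and $u-g(v)$ for every $g\in G$, even when $u=v$. Up to scaling, these include all the vectors $\lambda$, $v'+\lambda$ and $u'-\gamma v'+\lambda$.

Next, take $u_1,\dots,u_p$ with label $0$ and $w_1,\dots,w_p$ with a common label $\theta$. Contract each $w_i-g(u_i)$, where $g$ has multiplier $\gamma$. The $p$ translation terms cancel, so the only effect is to give each $u_i$ the label $\gamma\theta$. Thus all labels in $\Delta'$ are available.

Finally, given any labelling for $\Phi$, add a member $v$ whose label brings the total to $\sigma$, and contract $v'$.
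\end{proof}

\section{Preliminaries}\label{prelim}

Terminology follows Oxley~\cite{oxley}. From now on, a matroid is a finite family of vectors over $\F$, and all constants may depend on $\F$. We write $\spn X$ for the linear span of $X$, and $x^+$ for $\max(x,0)$. A vector is \emph{present} in $M$ if it is zero or a multiple of an element. A \emph{cocycle} is a linear functional on $\spn{E(M)}$. It \emph{meets} a set if it is non-zero on some element of that set.

A \emph{graph in $M$} is a graph whose vertices are affinely independent vectors, such that $u-v$ is present for each edge $uv$. Graphic matroids are uniquely representable, so every graphic restriction arises in this way. A \emph{clique} is a complete graph in $M$. After a translation its vertices are $0$ and a linearly independent set, which we call its \emph{star}. A cocycle that meets a clique has a support that spans the clique.

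A set $P$ is \emph{$c$-solid} if $r(X)+r(Y)\ge r(P)+c$ whenever $P=X\cup Y$ and neither $X$ nor $Y$ spans $P$. A $k$-connected matroid is $(k-1)$-solid. We use the following facts without reference.
\begin{itemize}
\item If $P$ is $c$-solid, then so is $\cl(P)$, and contracting an element of $P$ leaves a $(c-1)$-solid set.
\item If $P$ is $c$-solid and lies in $\spn X\cup\spn Y$, where $\dim(\spn X\cap\spn Y)<c$, then $P$ lies in $\spn X$ or in $\spn Y$.
\item Every cocircuit of a $c$-solid set $P$ has rank at least $\min(c,r(P))$.
\item If $P$ contains a clique of rank at least $r(P)-t$, and every cocircuit of $P$ has rank at least $g$, then $P$ is $(g-t)$-solid.
\end{itemize}
A set is \emph{round} if it is $c$-solid for all $c$.

\begin{theorem}\label{known}
For all $m$ and $n$ there is a constant $\alpha$ such that, for every matroid $M$,
\begin{enumerate}
\item if $M$ has no $M(K_m)$-minor, then it has at most $\alpha r(M)$ points~\cite{gw};
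\item if $M$ has no $\PG(n,p)$-minor, then it has at most $\alpha r(M)^2$ points~\cite{gkw}; and
\item if $M$ is round and $r(M)\ge\alpha$, then $M$ has an $M(K_m)$-minor~\cite{ggw03}.
\end{enumerate}
\end{theorem}

The next lemma is the main step in Chazelle's proof of Haussler's Packing Lemma~\cite{haussler}; see~\cite[Section~5.3]{matousek}. We apply it to vectors by viewing them as subsets of $I\times\F$. The first hypothesis bounds the VC-dimension.

\begin{lemma}\label{packing}
For each $a$ there is a constant $d$ with the following property. Let $\mathcal P\subseteq\F^I$ have at most $aj^2$ distinct restrictions to any $j\ge1$ coordinates, and let distinct members of $\mathcal P$ differ in at least $\delta\ge1$ coordinates. Then $\mathcal P$ has at least $|\mathcal P|/2$ distinct restrictions to some set of at most $d|I|/\delta$ coordinates.
\end{lemma}

The idea of the next proof is due to Davies, Hatzel, Knauer, McCarty and Ueckerdt~\cite{girth}. Parallel elements are allowed.

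\begin{lemma}\label{light}
For each $m\ge4$ there is a constant $\mu$ such that every matroid $M$ of positive rank with no $M^*(K_m)$-minor has a cocircuit of size at most $\mu|E(M)|/r(M)$.
\end{lemma}

\begin{proof}
We may assume that $r=r(M)\ge4$ and that the smallest cocircuit has size $\delta+2$ with $\delta\ge1$. Represent $M$ by $[I|A]$. Any two rows of $A$ differ in at least $\delta$ columns. The rows of a $j$-column submatrix of $A$ represent a minor of $M^*$ of rank at most $j$, so at most $q\alpha j+1$ of them are distinct. Lemma~\ref{packing} now gives $r/2\le q\alpha d|E(M)|/\delta+1$.
\end{proof}

The following is a form of Mader's argument~\cite{mader} for finding highly connected subgraphs. The rank of a family of sets means the rank of its union.

\begin{lemma}\label{split}
Let $f(x)=(x-c)^++A(x-b)^+$, where $b\ge c\ge1$ and $A\ge0$. Let $\cA$ be a family of $c$-solid sets with non-negative weights $w$. Suppose that
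\begin{equation}\label{half}
w(\cB)\le f(r(\cB))+\tfrac12
\end{equation}
for each subfamily $\cB$ whose union is $c$-solid or has rank at most $c$. Then \eqref{half} holds for all subfamilies. For those not covered by the hypothesis, $w(\cB)\le f(r(\cB))$.
\end{lemma}

\begin{proof}
Suppose that $\cB$ has rank $z>c$ and its union is not $c$-solid. Then $\cB$ splits into two subfamilies, of ranks $x,y<z$, with $x+y<z+c$. Since $f(x)+f(y)\le f(z)-1$, the result follows by induction.
\end{proof}

A set is \emph{$h$-framed} if it is represented by the sum of a matrix with at most two non-zero entries in each column and a matrix of rank at most $h$. This property passes to subsets. If $P/e$ is $h$-framed, then $P$ is $(h+1)$-framed. A vector is \emph{$2$-sparse} over a basis if it has at most two non-zero coordinates. The case $j=1$ of the next lemma is a representable counterpart of a theorem of Geelen and Nelson~\cite{gn}.

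\begin{lemma}\label{spanning}
For all $n$ and $j$ there is an integer $h_j$ with the following property. Let $M$ have no $\PG(n,p)$-minor, and let $J$ be a basis of $\spn{E(M)}$ that is the disjoint union of the stars of at most $j$ cliques. Then there is a subspace $L$, of dimension at most $h_j$, such that each element of $M$ is the sum of a vector in $L$ and a vector that is $2$-sparse over $J$. In particular, $M$ is $h_j$-framed.
\end{lemma}

\begin{proof}
A \emph{bundle} is a non-empty subset $R$ of one star. Let $x(R)$ be the sum of the coordinates of $x$ on $R$. For disjoint bundles $R_1,\dots,R_l$, the map $x\mapsto(x(R_1),\dots,x(R_l))$ represents a contraction of $M$, because its kernel is spanned by present vectors.

We try to choose elements $x_i$ and pairwise disjoint bundles $R_{i1},R_{i2},R_{i3}$ of size $p$, with $x_i(R_{ia})\ne0$ and $x_{i'}(R_{ia})=0$ for $i'<i$. At step $i$, group the unused members of $J$ into cells according to their star and their coordinates in $x_1,\dots,x_{i-1}$. Break up cells of size less than $3pq$ into singletons, and make each used member a singleton cell. Let $L$ consist of the vectors that are constant on cells. Its dimension is bounded in terms of $i$ and $j$. If $L$ is not as required, then some element $x_i$ differs in three coordinates from its most frequent value on the relevant cell. Join each such coordinate to $p-1$ coordinates of its cell that take the most frequent value. This gives the three bundles.

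Suppose that this continues for long enough. By Ramsey's Theorem we may assume that the star containing $R_{ia}$, the value $x_i(R_{ia})$, and the value $\beta_a=x_{i'}(R_{ia})$ for $i'>i$ depend only on $a$. Retain the $x_i$ for which $p+1$ divides $i$. For these $i$, let $S_{ia}=R_{ia}$ if $\beta_a=0$, and otherwise let
\[
S_{ia}=R_{i-1,a}\cup R_{i+1,a}\cup\dots\cup R_{i+p-1,a}.
\]
Now $x_i(S_{ia})$ is non-zero and depends only on $a$, while every other retained element vanishes on $S_{ia}$.

Index retained elements by the triples $(u_1,u_2,u_3)$ of vectors in $\GF(p)^{n+1}$. For each $a$ and each $u\ne0$, merge the bundles $S_{ia}$ for which $u_a=u$. After scaling, we get a minor containing all the vectors $e_1(u_1)+e_2(u_2)+e_3(u_3)$, where $e_a(0)=0$ and the other $e_a(u)$ form a basis. Contract those with $u_1+u_2+u_3=0$. This imposes exactly the relations that make $e_1=e_2=e_3$ additive. The vectors $e_1(u)$ then represent $\PG(n,p)$; a contradiction.
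\end{proof}

Combining this with the Sunflower Lemma and the finiteness of $\F$ gives the following.

\begin{corollary}\label{sunflower}
Let $M$ have no $\PG(n,p)$-minor and have a clique of rank at least $r(M)-j$. Every sufficiently long sequence of distinct present vectors, in terms of $n$, $j$ and $l$, has a subsequence of length $l$ of the form $z+\alpha u_i$ or of the form $z+\alpha u_i+\beta v_i$. Here $\alpha,\beta\ne0$, and the $u_i$ and $v_i$ are distinct members of the star.
\end{corollary}

\section{Completing a graph}\label{completing}

We use the fact that highly connected graphs are highly linked~\cite{lm}, in this form: if $G$ is sufficiently connected in terms of $s$, then any disjoint sets of at most $s$ vertices in total extend to disjoint connected sets. Rerouting through a highly linked subgraph is familiar from the work of Robertson and Seymour~\cite{rs}.

\begin{lemma}\label{complete}
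For each $s$ there is an integer $c_0(s)$ with the following property. Let $G$ be a $c_0(s)$-connected graph in $M$, and let $M^+$ be obtained by adding all differences of vertices of $G$. If $M^+$ has a simple minor $N$ with at most $s$ elements, then $M$ has an $(N\oplus M(K_s))$-minor.
\end{lemma}

\begin{proof}
Let $V=V(G)$, and let $W$ be the span of the differences of vertices. We identify $W$ with the vectors of $\F^V$ whose coordinates sum to zero. Write $N=(M^+/C)|X$. After contracting a maximal subset of $C$ that is independent modulo $W$, we may assume that $C\subseteq W$.

Choose a linear map $\pi$ onto a space of dimension $r(N)$ that kills $C$ and represents $N$ on $X$. Put $u$ and $v$ in the same class when $\pi(u-v)=0$. There are at most $q^s$ classes. Let $W_0$ be spanned by the differences within classes. Choose a set $C_1\subseteq C\cap E(M)$, of size at most $q^s$, that spans $C$ modulo $W_0$. Then $X$ represents $N$ modulo $\spn{C_1}+W_0$. The space $Y=\spn{X\cup C_1}\cap W$ has dimension at most $s+q^s$. Label each vertex by its coordinates in the vectors of a fixed basis of $Y$. Add $s$ empty classes, and let $l$ be the total number of classes.

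\begin{sublemma}
There is a partition of $V$ into $l$ connected, pairwise adjacent parts, each with the same label sum as the corresponding class.
\end{sublemma}

\begin{slproof}
For each label, put $pl$ vertices with that label in a set $S$, or all of them if there are fewer. Then $|S|$ is bounded in terms of $s$. By linkedness, $G-S$ has $l$ disjoint, connected, pairwise adjacent sets, each containing a neighbour of every vertex of $S$. Enlarge them to cover $G-S$. Now distribute $S$ among them so that each part has, modulo $p$, as many vertices of each label as the corresponding class.
\end{slproof}

Let $W_0'$ be spanned by the edges within parts. The two maps $W\to\F^l$ that sum over classes and over parts have kernels $W_0$ and $W_0'$, and they agree on $Y$. So $X$ represents $N$ modulo $\spn{C_1}+W_0'$. An element of $X-E(M)$ lies in $Y$, so it is congruent modulo $W_0'$ to an edge between two parts, which can replace it. The image of $Y$ vanishes on the last $s$ parts. Hence the edges between those parts give a copy of $M(K_s)$ skew to $X\cup C_1$.
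\end{proof}

Fix $c_0=c_0(s)$ for some $s$. A matroid is \emph{saturated} if, for each $c_0$-connected graph in it, all differences of vertices are present. Flats of saturated matroids are saturated. By Lemma~\ref{complete}, every simple matroid is a spanning restriction of a simple saturated matroid that has the same simple minors on at most $s$ elements. We call this a \emph{saturation}.

\begin{lemma}\label{types}
Let $M$ be saturated.
\begin{enumerate}
\item Let $G$ be a $(c_0+h)$-connected graph, and let the vectors $x_v$, for $v\in V(G)$, have affine span of dimension at least $|V(G)|-1-h$. If $x_u-x_v$ is present for all edges $uv$, then it is present for all pairs.
\item Let $V$ be the star of a clique, and let $\alpha,\beta\ne0$. If $z+\alpha u$ is present for $c_0+3$ members $u$ of $V$, then it is present for all $u\in V$. If $z+\alpha u+\beta v$ is present for $c_0+3$ disjoint pairs from $V$, then it is present for all distinct $u,v\in V$.
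\end{enumerate}
\end{lemma}

\begin{proof}
For (i), if $x_u\ne x_v$, delete at most $h$ other vertices to leave an affinely independent family. For (ii), apply (i) with $h=1$. In the first case use the vectors $-z$ and $\alpha u$, for $u\in V$. In the second, take $c_0+1$ given pairs $(u_i,v_i)$ that avoid the desired pair $(u_0,v_0)$. Use the vectors $z+\alpha u_i$ and $-\beta v_i$, which form two complete graphs joined by a matching.
\end{proof}

For the rest of this section, $M$ is saturated and has no $\PG(n,p)$-minor. Put $t=q^{h_1}$, and note that $t$ does not depend on $c_0$.

\begin{lemma}\label{chains}
There is a constant $B$ such that every chain $F_0\subsetneq\dots\subsetneq F_l$ of simple saturated restrictions of $M$, in which $F_0$ contains a clique of rank at least $r(F_l)-t$, has $l\le B$.
\end{lemma}

\begin{proof}
Pick $x_i\in F_i-F_{i-1}$. If $l$ is large, Corollary~\ref{sunflower} gives a subsequence of length $c_0+4$. By Lemma~\ref{types}(ii), its last term is present as soon as the others are; a contradiction.
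\end{proof}

\subsection*{A key lemma}

\begin{lemma}\label{improve}
For each $h$ there is an integer $c_1$ such that, if $P\subseteq E(M)$ is $h$-framed and $c_1$-solid with $r(P)\ge c_1$, then $\cl(P)$ contains a clique of rank at least $r(P)-t$. Moreover, if no clique spans $\cl(P)$, then some minor of $M$ consists of a clique and a vector in its span with four non-zero coordinates over the star.
\end{lemma}

\begin{proof}
Choose a basis $J$ of $\spn P$ and a subspace $L$ of dimension at most $h$ so that each element of $P$ is a vector of $L$ plus a $2$-sparse vector. Join $u,v\in J$ when $\{u,v\}$ is the support of one of these $2$-sparse vectors. Let $\Gamma$ be the group of maps $x\mapsto\lambda x+z$ with $\lambda\ne0$ and $z\in L$. Put
\[
\gamma=q^{h+1}\ge|\Gamma|,\quad c=c_0+h,\quad a=\gamma c+1,\quad \ell=4\gamma a+1,\quad k=\ell^3.
\]

\begin{sublemma}
If $c_1$ is large, then deleting at most $h$ vertices from the graph on $J$ leaves a $k$-connected graph $G$.
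\end{sublemma}

\begin{slproof}
If a set $S$ separates two sets of more than $h$ vertices each, then solidity gives $|S|\ge c_1-2h$. So at most $h$ vertices have degree less than $k+2h$; otherwise take $S$ to be the neighbourhood of $h+1$ of them. Delete these vertices. A cut of size less than $k$ in what remains has more than $h$ vertices on each side, which is impossible.
\end{slproof}

Given maps $g_v\in\Gamma$, call a pair $uv$ \emph{good} if $g_u(u)-g_v(v)$ is present. Call $U\subseteq V=V(G)$ \emph{complete} if some choice makes all its pairs good. Composing every $g_v$ with a fixed member of $\Gamma$ preserves goodness. If $uv$ is an edge of $G$, then each $g_u$ has a partner $g_v$ that makes $uv$ good. By Lemma~\ref{types}(i), the vertex set of a $c$-connected graph of good pairs is complete.

If two complete sets share $a$ vertices, we can make their choices agree on $c$ vertices, so their union is complete. Hence distinct maximal complete sets share fewer than $a$ vertices.

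\begin{sublemma}
$V$ is complete.
\end{sublemma}

\begin{slproof}
Suppose not. Call a maximal complete set \emph{big} if it has at least $\ell$ vertices, and call an edge \emph{loose} if it lies in no big set. Let there be $n_1$ big sets and $e$ loose edges. Let $d(v)$ count the big sets containing $v$, and let $n_0$ vertices have $d(v)=0$. Then
\[
X:=\sum_v(d(v)-1)^++e/\ell^2\ \ge\ \ell(n_0+n_1)/4 .
\]
Indeed, a vertex with $d(v)=0$ is on at least $k$ loose edges. A big set either has $\ell/2$ vertices with $d(v)\ge2$, or, by connectivity, sends $k/2$ loose edges out from its vertices with $d(v)=1$.

For each big set, compose a good choice with an independent uniformly random member of $\Gamma$. Let each vertex with $d(v)\ge1$ take its map from one fixed big set containing it, and give the other vertices independent random maps. For a big set $U$, let $U'$ consist of the vertices whose map agrees with the choice for $U$. Let $e'$ count the good loose edges. By taking expectations, some outcome has
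\[
\sum_U|U'|-(|V|-n_0)+e'/\ell^2\ge X/\gamma .
\]

Apply Lemma~\ref{split} with $A=0$ in the cycle matroid of the complete graph on $V$. The family consists of the good loose edges, with weight $1/\ell^2$, and the complete graphs on the sets $U'$ with $|U'|>a$, with weight $|U'|-1-c$. A subfamily with $c$-solid union forms a complete or $c$-connected graph, so its vertex set is complete. If it includes some $U'$, this vertex set lies in $U$, and the subfamily has no other member. If not, it has fewer than $\ell$ vertices and weight at most $1/2$. So the lemma applies and gives $\sum_U(|U'|-a)+e'/\ell^2\le|V|$. Thus $X/\gamma\le n_0+an_1$, contradicting $\ell>4\gamma a$.
\end{slproof}

It follows that a largest clique $Q$ in $\cl(P)$ has rank $r(P)-j$ for some $j\le2h+1$. Partition the points of $\cl(P)-\cl(Q)$ into parallel classes of $\cl(P)/Q$. As $c_1$ is large, every cocircuit of $\cl(P)$ is large. So there are $j$ classes, independent modulo $Q$, that each have many points. Apply Corollary~\ref{sunflower} to each of them.

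The form $z+\alpha u_i$ cannot occur. If it did, the vector $-z\notin\spn Q$ would be adjacent to many vertices of the clique $\alpha Q$, and saturation would give a larger clique. So from each of the $j$ classes we can pick two vectors $z+\alpha u+\beta v$ and $z+\alpha u'+\beta v'$, with all $4j$ members of the star distinct. Contract one vector from each pair. This leaves $Q$ and $j$ vectors in its span, with disjoint supports of size four. By Lemma~\ref{spanning}, if $j>t$ then two of them differ by a vector with at most four non-zero coordinates; a contradiction.
\end{proof}

\section{The case with no large cographic minor}\label{free}

In this section we prove the following.

\begin{theorem}\label{clique}
For each $m\ge4$ there is an integer $t$ such that, for each $s\ge\binom m2$, there is an integer $k$ with the following property. If $M$ is simple and $k$-solid, has rank at least $k$, and has no $M^*(K_m)$-minor, then every saturation of $M$ with respect to $c_0(s)$ has a clique of rank at least $r(M)-t$.
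\end{theorem}

Throughout the section, $M$ is a simple saturated matroid with no $M^*(K_m)$-minor. Since $M^*(K_m)$ is regular, $M$ has no $\PG(n,p)$-minor for some $n$ depending only on $m$. Take $t$ and $B\ge1$ from Section~\ref{completing} and $\mu\ge1$ from Lemma~\ref{light}. Put $h=h_{2t+2}+1$, take $c_1\ge1$ from Lemma~\ref{improve}, and put
\[
c=2c_1,\qquad g=2c+t+c_0+1,\qquad \kappa=q^{2g+t+2}.
\]
Let $\eta$ be the reciprocal of an integer, with $\eta\le1/(16\mu B\kappa)$.

\subsection*{Some preparatory lemmas}

A flat $F$ is \emph{rich} if it contains a clique of rank at least $\max(g,r(F)-t)$ and every cocircuit of $M|F$ has rank at least $g$. Rich flats are $(c+1)$-solid. The closure of a clique of rank at least $g$ is rich. A \emph{block} is a maximal rich flat, and a \emph{single} is an element that lies in no block. A \emph{node} is a block or a single.

\begin{lemma}\label{blocks}\leavevmode
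\begin{enumerate}
\item If $P$ is $h$-framed and $c_1$-solid, then all rich flats in $\cl(P)$ lie in one block, and $P$ contains at most $q^{g+t}$ singles.
\item If $F$ is a block, then each parallel class of $M/F$ has fewer than $q^g$ elements.
\item Distinct blocks meet in a set of rank less than $c_1$.
\item Let $F$ be a block and let $F'$ be another node. Say that $F'$ \emph{spoils} $e\in F$ if $e\in F'$, or $\cl(F'\cup e)-F'$ contains a single. Then $F'$ spoils at most $\kappa$ elements of $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), let $Q$ be a largest clique in $\cl(P)$. If $r(P)\ge c_1$, then $r(Q)\ge r(P)-t$ by Lemma~\ref{improve}. So if $r(Q)<g$, then $r(P)<g+t$ and $\cl(P)$ has no rich flat, and we are done. Otherwise, the closure $R$ of the union of all rich flats in $\cl(P)$ contains $Q$ and is rich. Each parallel class of $\cl(P)/R$ has rank less than $g$ in $M$, since otherwise adding it to $R$ would give a rich flat. Hence $|\cl(P)-R|\le q^{g+t}$.

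For (ii), suppose that the class has rank at least $g$ in $M$. Then its union with $F$ is $c_1$-solid and, by Lemma~\ref{spanning}, $h$-framed. By Lemma~\ref{improve} it is rich; a contradiction.

Now let $F$ and $F'$ be distinct blocks, and let $P=\cl(F\cup F')$. Then $\spn P$ has a basis consisting of the star of one clique, part of the star of another, and at most $2t$ further elements. So $P$ is $h$-framed, and by (i) it is not $c_1$-solid. Thus $P=X\cup Y$, where $F\subseteq\spn X$ and $F'\subseteq\spn Y$, and $Z=\spn X\cap\spn Y$ has dimension less than $c_1$. This proves (iii).

Suppose that $x=\alpha e+y$ is a single, where $e\in F$, $\alpha\ne0$ and $y\in\spn{F'}$. If $x\in\spn Y$, then $e\in Z$. Otherwise $y\in Z$, so $x\in\spn F+Z$ and $e\in\spn x+Z$. By (ii), there are at most $q^{c_1+g}$ such $x$. This proves (iv) when $F'$ is a block. When $F'$ is a single, (ii) leaves fewer than $q^g$ choices for $x$, and each determines $e$.
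\end{proof}

The next lemma compares $M$ with a saturation $M'$ of the simplification of $M/e$. Let $f$ be as in Lemma~\ref{split}.

\begin{lemma}\label{transfer}
Let $\cA$ consist of rich flats contained in distinct blocks of $M$, and of singles whose images in $M/e$ are distinct points. Give each single weight $\eta$. Give each flat a weight of at most $f(x)+1/4$, where $x$ is the rank of its image. Suppose that all the images lie in one block $G$ of $M'$. Then either $\cA$ has weight at most $f(r(G))$, or $\cA$ consists of at most $\kappa$ singles and one flat whose image spans $G$.
\end{lemma}

\begin{proof}
We first show that a subfamily $\cB$ whose image is $c$-solid has at most one flat and at most $\kappa$ singles. Let $P$ be its union in $M$. By Lemma~\ref{spanning}, $G$ is $(h-1)$-framed, so $P$ is $h$-framed. By Lemma~\ref{blocks}(i), we may assume that $P$ is not $c_1$-solid, and so $e\in\spn P$.

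Write $P=X\cup Y$ with neither set spanning and $r(X)+r(Y)<r(P)+c_1$. The image of one of these sets, say $X$, must span the image of $P$. So $r(X)=r(P)-1$, the set $X$ maps isomorphically, and $r(Y)\le c_1$. Every flat of $\cB$ lies in $\cl(X)$. If $r(X)\le3c_1$, then $\cB$ has no flats and we are done. Otherwise $X$ is $c_1$-solid: given a cover $X_1\cup X_2$ showing that it is not, with $r(X_1)\ge r(X_2)$, the sets $X_1$ and $X_2\cup Y$ would show that the image of $P$ is not $c$-solid. Now Lemma~\ref{blocks}(i) applies to $X$, and $|Y|\le q^{c_1}$.

A subfamily whose image has rank at most $c$ consists of at most $\kappa$ singles. As $\eta\kappa\le1/4$, the hypothesis of Lemma~\ref{split} holds for the images. If the whole image has rank more than $c$ and is not $c$-solid, that lemma gives the bound. Otherwise $\cA$ has at most one flat and at most $\kappa$ singles. Since $f(r(G))\ge f(r(G)-1)+1$, the result follows.
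\end{proof}

\subsection*{Two counts}

For a rich flat $F$, let $\ell(F)$ be the greatest length $l$ of a chain as in Lemma~\ref{chains} with $F_l=F$. Put $w(F)=r(F)-c+\ell(F)/(4B)$. Give each single weight $\eta$, and let $w(M)$ be the total weight of the nodes. Note that $r(F)\le2w(F)$.

\begin{lemma}\label{weak}
There is a constant $C\ge1$ such that $w(M)\le Cr(M)$ for all $M$.
\end{lemma}

\begin{proof}
Take $C$ large, and let $M$ be a counterexample of least rank. Put $C'=w(M)/r(M)$. For every $e$, the matroid $M'$ above satisfies $w(M)-w(M')>C'$.

Apply Lemma~\ref{light} to the matroid formed by the singles and $1/\eta$ copies of a basis of each block. We get a cocircuit $D$ of $M$ that meets $N_1$ blocks and $N_0$ singles, where
\[
N_1+\eta N_0\le2\mu C'.
\]
For $e\in D$, let $d(e)$ count the blocks containing $e$. Let $\tau(e)$ count the singles $y\in D-e$ such that the line through $e$ and $y$ is \emph{long}, meaning that it has at least three points.

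\begin{sublemma}\label{loss}
$w(M)-w(M')\le(g+t+2)\,d(e)+\eta\,(1+q\tau(e)+q^gN_1)$.
\end{sublemma}

\begin{slproof}
Form $\cA$ from the nodes as follows. Discard $e$, if it is a single, and discard the singles on long lines through $e$. Each such line has another point in $D$. So, by Lemma~\ref{blocks}(ii), we discard at most $1+q\tau(e)+q^gN_1$ singles. For each block containing $e$, delete a vertex from a largest clique so that the rest does not span $e$. Replace the block by the closure of this smaller clique if that has rank at least $g$, and otherwise discard the block. This costs at most $g+t+2$.

It remains to show that $w(\cA)\le w(M')$. Each flat of $\cA$ maps isomorphically, so its image lies in a block of $M'$. Assign each member of $\cA$ to a block of $M'$ containing its image, where possible. The unassigned members become distinct singles of $M'$. For a block $G$, apply Lemma~\ref{transfer} with $f(x)=(x-c)^+$. In the exceptional case, with flat $F$, we have $\ell(G)\ge\ell(F)$. If any single is assigned to $G$, then its image is not a point of the image of $F$, so $\ell(G)>\ell(F)$. As $\eta\kappa\le1/(4B)$, the weight assigned to $G$ is at most $w(G)$ in all cases.
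\end{slproof}

We have $\eta q^gN_1\le C'/8$. So it suffices to find $e\in D$ with $(g+t+2)d(e)\le C'/8$ and $\eta q\tau(e)\le C'/8$.

Suppose first that $\eta qN_0\le C'/8$. If no $e$ works, then every element of $D$ lies in more than $C'/(8(g+t+2))$ of the $N_1\le2\mu C'$ blocks. Two blocks share at most $q^{c_1}$ elements. Counting incidences within one block shows that each block has boundedly many elements in $D$, and counting all incidences then bounds $|D|$. These bounds do not depend on $C'$. The intersections of the blocks with $D$ have rank at least $g$, so they are distinct. Thus $N_1$ is bounded, which is absurd for large $C$.

So $N_0$ is large. Join two singles of $D$ when their line is long. Singles have $d(e)=0$, so if none works then this graph has minimum degree at least $N_0/(16\mu q)$. It therefore has a large complete bipartite subgraph. By Ramsey's Theorem and the finiteness of $\F$, we find linearly independent singles $x_1,\dots,x_g,y_1,\dots,y_g$ and a scalar $\gamma\ne0$ with every $x_i-\gamma y_j$ present. The vectors $0$, $x_i$ and $\gamma y_j$ are then the vertices of a $g$-connected graph in $M$. By saturation, $x_1$ lies in a clique of rank $2g$, and hence in a block; a contradiction.
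\end{proof}

Now let $f(x)=(x-c)^++2C(x-b)^+$. Define $w'(M)$ by giving each block $F$ weight $f(r(F))$ and each single weight $\eta$. What matters in the next lemma is that the constant equals the eventual slope of $f$.

\begin{lemma}\label{tight}
If $b$ is large enough, then $w'(M)\le(2C+1)r(M)$ for all $M$.
\end{lemma}

\begin{proof}
Choose integers $i\ll j\ll b$, each large in terms of the earlier constants. Let $M$ be a counterexample of least rank $r$. Call a block \emph{huge} if its rank exceeds $b$. By Lemma~\ref{weak}, there are at most $2Cr/b$ huge blocks, and their ranks sum to at least $r/2$. Put $l=8\mu C^2/\eta$.

\begin{sublemma}
For some huge block $F$, there are $j$ cocycles that are linearly independent on $\spn F$ and each meet at most $l$ nodes.
\end{sublemma}

\begin{slproof}
Let $M_0$ consist of the singles and a basis of each block, so $|E(M_0)|\le Cr/\eta$. Let $Z$ be the common kernel of all cocycles that meet at most $l$ nodes. If $\dim Z>r/(8C)$, contract a subset of $E(M_0)$ that is a basis modulo $Z$, and apply Lemma~\ref{light}. This gives a cocycle that meets at most $l$ nodes and is non-zero on $Z$; a contradiction.

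So if the claim fails, the huge blocks span a flat of rank at most $r/(8C)+2Cjr/b$. They are blocks of that flat. By Lemma~\ref{weak}, their ranks sum to at most $r/4+4C^2jr/b<r/2$; a contradiction.
\end{slproof}

Let $Q$ be a largest clique in $F$. At least $j-t$ of these cocycles are independent on $\spn Q$. Apply the Sunflower Lemma to their values on singles, and take differences in pairs. We obtain cocycles $\xi_1,\dots,\xi_i$, independent on $\spn Q$, such that each meets at most $2l$ nodes and no single meets two of them.

Choose $i+1$ vertices of $Q$ whose images under $(\xi_1,\dots,\xi_i)$ are affinely independent. The edges between them have pairwise non-parallel, non-zero images. So at least $\binom i2$ of these edges meet two of the cocycles. At most $2li\kappa$ of them are spoiled by a node, other than $F$, that meets one of the cocycles. A cocircuit of $M|F$ of rank exactly $g$ avoids $Q$, so such cocircuits span at most $q^{t+g}$ edges in total. As $i$ is large, some edge $e$ meets two of the cocycles and is of neither kind.

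No node $F'\ne F$ spoils $e$. Indeed, if $e\in F'$, then $F'$ meets one of the cocycles. If $x=\alpha e+y$ is a single with $\alpha\ne0$ and $y\in\spn{F'}$, then one of the two cocycles meeting $e$ vanishes on $x$. That cocycle is non-zero on $y$, so again $F'$ meets it.

Thus $F$ is the only block containing $e$, and the image of $F$ still spans a rich flat. The singles have distinct images, none of them spanned by the image of a block. Assign nodes to blocks of $M'$ as in~\ref{loss}, now giving $F$ the weight $f(r(F)-1)$. In the exceptional case of Lemma~\ref{transfer} there are no singles. Hence $w'(M')\ge w'(M)-(2C+1)$, contradicting the choice of $M$.
\end{proof}

\subsection*{The proof of Theorem~\ref{clique}}

\begin{proof}
Choose $b'\gg b$ and then $k\gg b'$. We may replace $M$ by its saturation. Suppose that no block is spanning. Call a block \emph{giant} if its rank is at least $b'$. Let there be $N$ giant blocks, and let $S$ be the sum of the ranks of the other nodes. With $\eta'=\eta/(2C+1)$, Lemma~\ref{tight} gives
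\[
\sum_{F\text{ giant}}r(F)-bN+\eta'S\le r(M).
\]

Let $M_0$ be the disjoint union of one basis from each node, and let $\nu$ be its corank. Contract the bases of the giant blocks in $M_0$, and let $\bar r$ be the rank of the result. A cocircuit of $M$ has rank at least $k$. If it avoids the giant blocks, it therefore meets at least $k/b'$ nodes. So Lemma~\ref{light} gives $\bar r\le\mu b'S/k\le\eta'S/2$.

Let $\nu_0$ be the sum of the ranks of the giant blocks minus the rank of their union. The displayed inequality yields $\nu_0+\eta'S/2\le bN$. In particular, $N>0$ and
\[
\nu\le\nu_0+S\le2bN/\eta'.
\]
By Theorem~\ref{known}(i), $M_0^*$ has at most $2\alpha bN/\eta'$ points, whichever bases we choose. We now choose bases for which it has at least $b'N/4$ points; this is a contradiction.

Let $Z$ be the kernel of the sum map from the direct sum of the spans of the nodes onto $\spn{E(M)}$. The coordinate functionals of the chosen bases, restricted to $Z$, represent $M_0^*$. For a giant block $F$, the functionals on $\spn F$ give a subspace $D_F$ of $Z^*$ that does not depend on the bases. Its dimension $\lambda$ is at least $\dim(\spn F\cap\spn{E(M)-F})$. Since $M$ is $k$-solid and $F$ is not spanning, $\lambda\ge b'$.

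Treat the giant blocks in turn. When we reach $F$, at most $\alpha\lambda$ points of $D_F$ have been used, by Theorem~\ref{known}(i). Start with a basis of $F$ containing the star $u_1,u_2,\dots$ of a largest clique. Among the corresponding functionals $\phi_1,\phi_2,\dots$, choose $\lambda-t$ that are independent on $Z$. Their pairwise sums are distinct points of $D_F$. Take a maximal matching of pairs whose sum is an unused point. At most $\sqrt{2\alpha\lambda}+1$ indices are unmatched, so the matching has at least $\lambda/4$ pairs. For each such pair $\{i,j\}$, replace $u_j$ by $u_j-u_i$. This replaces $\phi_i$ by $\phi_i+\phi_j$. So $F$ contributes at least $b'/4$ new points, as required.
\end{proof}

\begin{corollary}\label{sparse}
For all $m\ge4$ and $c$ there is an integer $d$ such that every non-empty simple matroid with no $M^*(K_m)$-minor, and with no $c$-connected graph in it, has a cocircuit of size at most $d$.
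\end{corollary}

\begin{proof}
Take $c_0\ge c$. The matroid is saturated and has no blocks. Apply Lemmas~\ref{weak} and~\ref{light}.
\end{proof}

\section{The case with a large cographic minor}\label{both}

In this section we prove the following.

\begin{theorem}\label{onesided}
For each $n$ there are $m$, $k$ and $C$ such that a matroid $M$ with no $\PG(n,p)$-minor has no $M^*(K_m)$-minor, provided that either
\begin{enumerate}
\item $M$ is $k$-solid and has more than $Cr(M)$ points; or
\item $M$ is properly $k$-connected and $|E(M)|\ge2r(M)$.
\end{enumerate}
\end{theorem}

\subsection*{Some preparatory lemmas}

\begin{lemma}\label{lift}
Let $m$ be large in terms of $a$ and $j$. If a set of vectors represents $M(K_m)$ modulo a subspace $Z$ of dimension at most $j$, then it has an $M(K_{a,a})$-restriction.
\end{lemma}

\begin{proof}
After scaling, the vectors are $x_u-x_v+z_{uv}$ for $u<v$, where the $x_u$ are affinely independent modulo $Z$ and $z_{uv}\in Z$. By Ramsey's Theorem, $z_{uv}$ has a constant value $z$ on some $2a$ vertices. Add $z$ to the first $a$ of the $x_u$.
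\end{proof}

It follows that, for $m'$ large in terms of $m$, deleting or contracting one element from a matroid with an $M(K_{m'})$-minor leaves an $M(K_m)$-minor. Indeed, the clique is changed by at most one elementary lift or projection, and a projection costs only one vertex. The dual statement holds too.

\begin{lemma}\label{sum}
For each $n$ there are $m$ and $k$ such that every $k$-solid matroid $M$ with an $(M(K_m)\oplus M^*(K_m))$-minor has a $\PG(n,p)$-minor.
\end{lemma}

\begin{proof}
Suppose not. Put $l=q^{h_1}+1$, choose $w$ large, and put $k=j=lw$. Then choose $a\gg j$ and $m\gg a$. Let the minor be $N=N_1\oplus N_2$, where $N_1\cong M(K_m)$.

Say that a set \emph{divides} if it contains more than half of $E(N_1)$ and less than half of $E(N_2)$. In any matroid with $N$ as a minor, a set $X$ with $\lambda(X)\le j$ contains either at most $q^j$, or all but at most $q^j$, of the elements of each $N_i$. In $M$, every dividing set has $\lambda\ge j$. Let $M_1$ be a minimal minor of $M$ that has this property and has $N$ as a minor.

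By minimality, for each $e\in E(M_1)-E(N)$ there is a dividing set $X$ avoiding $e$ with $\lambda(X)=\lambda(X\cup e)=j$. There is such an $e$, since $N$ is disconnected. By submodularity, the dividing sets with $\lambda=j$ are closed under union and intersection. So the least such set $X_0$ lies in $E(N)$, as does the complement $Y_0$ of the greatest. The elements contracted to obtain $N$ span a space that meets $\spn{X_0}$ in dimension at most $j$. By Lemma~\ref{lift} and its dual, there are sets $Q\subseteq X_0\cap E(N_1)$ and $Q'\subseteq Y_0\cap E(N_2)$ such that $M_1|Q$ and $M_1^*|Q'$ are isomorphic to $M(K_{a,a})$. The least value of $\lambda$ on a set containing $Q$ and avoiding $Q'$ is $j$.

Remove the elements outside $Q\cup Q'$ one at a time, keeping this value, by Tutte's Linking Theorem. When an element is in $\cl(Q)$ we delete it, and when it is in $\cl^*(Q')$ we contract it. We obtain $M_2$ on $Q\cup Q'$ with $\lambda(Q)=j$, with $M_2|Q\cong M(K_{a,a})$, and with $M_2/Q\cong M^*(H)$ for $H=K_{a,a}$. By Lemma~\ref{complete}, we may complete $Q$ to a clique without creating a $\PG(n,p)$-minor.

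After scaling $Q'$, the signed sum of the elements at each vertex $v$ of $H$ is a vector $y_v\in\spn Q$. These vectors span a space of dimension $j$. For $U\subseteq V(H)$, put $y(U)=\sum_{v\in U}y_v$. If we contract the complement in $Q'$ of a spanning tree of $H$, then each tree edge becomes $\pm y(U)$, where $U$ is a side of its fundamental cut.

Take $j$ vertices with independent $y_v$, and split them into $l$ groups of size $w$. The subset sums in a group take $2^w$ values on some $w$ coordinates of the star. As $w$ is large, we can greedily choose a subset $U_i$ of each group so that the vectors $y(U_i)$ differ pairwise in more than four coordinates. Add to each $U_i$, from each side of $H$, some $p$ new vertices with equal values of $y_v$. This makes $U_i$ connected and does not change $y(U_i)$. Now one spanning tree has all the $U_i$ as sides of fundamental cuts. So all the $y(U_i)$ are present in a minor spanned by the clique, contradicting Lemma~\ref{spanning}.
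\end{proof}

A matroid is \emph{$d$-thick} if it has a non-empty simple restriction in which every cocircuit has more than $d$ elements. The next proof follows the method of Geelen and Whittle~\cite{gw}; we need to keep track of the intermediate minors.

\begin{lemma}\label{path}
For all $d$ and $c$ there is a constant $C$ with the following property. If $M$ has more than $Cr(M)$ points, then some sequence of single-element deletions and contractions leads from $M$ to a matroid with a clique of rank $c$, and passes only through $d$-thick matroids.
\end{lemma}

\begin{proof}
For a family $\cF$ of round flats of rank $i\ge1$, let $\cF^+$ consist of the rank-$(i+1)$ flats that contain two members of $\cF$ and an element outside both. These flats are round.

Suppose that $M$ is not $d$-thick. Then we can empty its simplification by successively deleting at most $r(M)$ cocircuits of size at most $d$. So $M$ has at most $dr(M)$ points. A round flat is spanned by its intersection with the first of these cocircuits that it meets. For a flat in $\cF^+$, that cocircuit is also the first to meet some member of $\cF$. Hence $|\cF^+|\le2^d|\cF|$.

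Take $R$ large and $C=\lambda_0\gg\lambda_1\gg\dots\gg\lambda_R\ge2^d$. First contract elements for as long as the number of points stays above $\lambda_0$ times the rank. At the end, every point is on at least $(\lambda_0-1)/q$ long lines. So the family $\cF$ of points satisfies $|\cF^+|>\lambda_1|\cF|$.

Suppose now that $\cF$ is a family of round rank-$i$ flats with $|\cF^+|>\lambda_i|\cF|$. For a point $e$, let $\cF_e$ consist of the flats of $M/e$ spanned by members of $\cF$ that avoid $e$. Contract points, replacing $\cF$ by $\cF_e$, for as long as the inequality persists. At the end, every point $e$ satisfies
\[
|\cF^+|-|(\cF_e)^+|>\lambda_i(|\cF|-|\cF_e|).
\]
Sum over $e$. Each member of $\cF^+$ has a point whose contraction merges two members of $\cF$ inside it. So the right side sums to at least $\lambda_i|\cF^+|$. A member of $\cF^+$ is lost only if it contains $e$, or merges with another inside a member of $\cF^{++}$ that contains $e$. So the left side sums to at most $q^{i+1}|\cF^+|+q^{2i+4}|\cF^{++}|$. Therefore $|\cF^{++}|>\lambda_{i+1}|\cF^+|$, and we continue with $\cF^+$.

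Eventually there is a round flat of rank $R$. Delete the other elements. By Theorem~\ref{known}(iii), further contractions produce a clique of rank $\max(c,d+1)$. During these last steps there is always a round flat of rank more than $d$, so the matroid stays $d$-thick.
\end{proof}

\begin{lemma}\label{dense}
For each $m\ge4$ there is a constant $C$ such that every matroid $M$ with an $M^*(K_m)$-minor and more than $Cr(M)$ points has an $(M(K_m)\oplus M^*(K_m))$-minor.
\end{lemma}

\begin{proof}
Suppose not. Put $c=c_0(\binom m2)$, and take $m'$ as in the remark after Lemma~\ref{lift}. Take $d$ from Corollary~\ref{sparse} for $m'$ and $c$, and take the sequence given by Lemma~\ref{path}.

If a term has an $M^*(K_m)$-minor, then by Lemma~\ref{complete} it has no $c$-connected graph in it. Being $d$-thick, it must have an $M^*(K_{m'})$-minor. So the next term has an $M^*(K_m)$-minor. By induction the last term has one, yet it has a clique of rank $c$; a contradiction.
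\end{proof}

\subsection*{The proof of Theorem~\ref{onesided}}

\begin{proof}
Take $m$ from Lemma~\ref{sum} and an integer $C$ from Lemma~\ref{dense}, and let $k$ be large. These lemmas prove (i).

In case (ii), they show that no minor of $M$ has both an $M^*(K_m)$-minor and more than $C$ times its rank in points. Put $r=r(M)\ge k-1$. As $M$ is simple, we may assume that $|E(M)|\le Cr$. Represent $M$ by $[I|A]$. Then $A$ has at least $r$ columns, and any two differ in at least $k-2$ rows. By Theorem~\ref{known}(ii) and Lemma~\ref{packing}, there is a set of $\lceil r/(8qC)\rceil$ rows on which at least $r/2$ columns are distinct.

Contract the other basis elements to obtain $M_1$. Then $M_1$ has more than $Cr(M_1)$ points. Also $|E(M_1)|\le8qC^2r(M_1)$, and every cocircuit of $M_1$ has at least $k$ elements. By Lemma~\ref{light}, $M_1$ has an $M^*(K_m)$-minor; a contradiction.
\end{proof}

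\section{From cliques to patterns}\label{extract}

In a given matroid there may be no clear line between the kinds of element that are rare and those that are abundant. Passing to a sequence supplies one.

\begin{theorem}\label{sequence}
Let $M_1,M_2,\dots$ be simple matroids with no $M^*(K_m)$-minor, such that $M_i$ is $i$-solid and has rank at least $i$. Then there are a pattern $\Pi$ and an infinite subsequence such that
\begin{enumerate}
\item each term is a spanning restriction of some $U(\Pi,\delta)$, with $\sum_v\delta_v$ the same for all terms; and
\item each $U(\Pi,\delta)$ is a minor of all but finitely many terms.
\end{enumerate}
\end{theorem}

\begin{proof}
We repeatedly pass to subsequences. We also repeatedly replace the terms by simple extensions $M_i'$ of the same rank. Call such a replacement \emph{safe} if, for every simple $N$ and all large $i$, the matroid $M_i'$ has an $N$-minor only if $M_i$ does. A finite succession of safe replacements is safe.

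Saturate $M_i$ with respect to $c_0(s_i)$, where $s_i\to\infty$ slowly. This is safe. By Theorem~\ref{clique}, each term now has a clique of rank at least $r(M_i)-t$, where $t$ does not depend on $i$. Let $V_i$ be its star.

By Lemma~\ref{spanning}, on a subsequence there is a fixed space $T=W\oplus H$ and there are labels $\delta^i\colon V_i\to H^*$ such that
\[
\spn{E(M_i)}=(\F^{V_i}\oplus T)\Big/\Big\{x-\sum_v\delta^i_v(x)v:x\in H\Big\},
\]
and each element is, up to scaling, of the form $z$, $v+z$ or $u-\gamma v-z$ with $z\in T$. Here $W$ is a complement of $\spn{V_i}$, and $H$ accounts for the projection of $L$ onto $\spn{V_i}$. Fix such an expression for each element. Its \emph{type} consists of its form, $z$ and $\gamma$, and there are finitely many types. A type is \emph{full} if all vectors of that type are present. We use two operations.

First, suppose that the number of elements of some type with pairwise disjoint supports in $V_i$ tends to infinity. We make this type full. This is safe: for fixed $s$ and large $i$, Lemma~\ref{types}(ii) shows that a saturation with respect to $c_0(s)$ contains all the new vectors.

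Second, we can \emph{absorb} a bounded subset of $V_i$ by moving it into $W$. On a subsequence, the absorbed vectors have fixed labels, so all types change in the same way for every term. The vectors of a full type give rise only to full types and to elements of the form $z$.

Now proceed in three steps. On a subsequence, each type of the form $u-\gamma v-z$ has a matching number that is bounded or tends to infinity. Make the latter types full, and absorb a vertex cover for the former. Next treat the types of the form $v+z$ in the same way. Finally, pass to a subsequence on which the multiplicity of each label is bounded or tends to infinity, and absorb the members of $V_i$ whose labels have bounded multiplicity.

After these steps, every type that involves $V_i$ and occurs is full. On a further subsequence, the set of types that occur and the sum of the labels are constant. Let $\Delta$ be the set of remaining labels, and factor their common kernel out of $H$. The terms are now the matroids $U(\Pi,\delta^i)$ for one pattern $\Pi$, which proves (i).

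Every label occurs in $\delta^i$ unboundedly often. So any $U(\Pi,\delta)$ is obtained from $U(\Pi,\delta^i)$, for large $i$, by contracting members of $V_i$ and simplifying. Since the replacements were safe, (ii) follows.
\end{proof}

\section{Conclusion}

The dual of a matroid with no $\PG(n,p)$-minor has no $\PG(n',p)$-minor, for some $n'$ depending on $n$. So Theorems~\ref{onesided} and~\ref{sequence} and Lemma~\ref{groups} combine as follows.

\begin{theorem}\label{combined}
Let $M_i$ be a properly $i$-connected matroid with no $\PG(n,p)$-minor, for each $i$. After passing to a subsequence, and possibly dualising every term, there is a template $\Phi$ such that every term conforms to $\Phi$, and every matroid conforming to $\Phi$ is a minor of all but finitely many terms.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
List the countably many templates whose conforming matroids all lie in $\cM$, and likewise for the class of duals. If the theorem fails, then for each $i$ there is a properly $i$-connected $M_i\in\cM$ that is not accounted for by the first $i$ templates on either list. The template given by Theorem~\ref{combined} is on one of the lists; a contradiction.
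\end{proof}

\begin{proof}[Proof of Theorem~\ref{excluded}]
List the $\F$-representable excluded minors for $\cM$, starting with one that is a minor of $\PG(n,p)$. If the theorem fails, then for each $i$ there is a properly $i$-connected $\F$-representable $M_i\notin\cM$ that has none of the first $i$ as a minor. By Theorem~\ref{combined}, some term is a minor of infinitely many others. That term contains an excluded minor from the list; a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{growth}]
Argue as for Theorem~\ref{main}, using Theorems~\ref{onesided}(i) and~\ref{sequence}. We obtain $k$ and finitely many patterns with the following properties. All their matroids lie in $\cM$. Every simple $k$-solid $M\in\cM$ with $r(M)\ge k$ and $|E(M)|>kr(M)$ is a spanning restriction of one of these matroids. There is at least one pattern, since $\cM$ contains the cliques.

Among the polynomials given by Lemma~\ref{count}, let $P$ be the one that is largest for all $r\ge r_0$, say. It is attained in $\cM$ for all large $r$. Put $A_0=\max(q^k,P(k))$, and take $A\ge\max(A_0,q^{r_0},k(k+1))$. Define $f(x)=A_0$ for $x\le k$, and
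\[
f(x)=\max\bigl(P(x),\,A(x-k)+A_0\bigr)\quad\text{for }x\ge k.
\]
Then $f$ is convex for $x\ge k$, with increments at least $A_0$. So $f(x)+f(y)\le f(z)$ whenever $z>k$, $x,y<z$ and $x+y<z+k$.

We claim that $|E(M)|\le f(r(M))$ for every simple $M\in\cM$. This is immediate if $r(M)\le\max(k,r_0)$ or $|E(M)|\le kr(M)$. Otherwise it follows from the patterns if $M$ is $k$-solid, and by induction on the rank if not. Since $f(r)=P(r)$ for large $r$, we are done.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mader}]
Take $m$, $k$ and $C_1$ from Theorem~\ref{onesided}, and take $d$ from Corollary~\ref{sparse}. Put $f(x)=A(x-k)^++q^k$, where $A\ge\max(q^{2k},2C_1,2d)$, and let $C=A+q^k$. Choose a minimal flat $X$ with $|X|>f(r(X))$. Then $r(X)>2k$, so $|X|>Ar(X)/2$. As in the previous proof, minimality implies that $X$ is $k$-solid. So $M|X$ has no $M^*(K_m)$-minor. If there were no $c$-connected graph in $M|X$, then repeatedly deleting small cocircuits would give $|X|\le dr(X)$; a contradiction.
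\end{proof}

\begin{proof}[Proof of Theorem~\ref{ternary}]
Since $\PG(2,3)$ contains $F_7^-$, Theorem~\ref{onesided} and duality let us assume that $M$ has no $M^*(K_m)$-minor. Saturate $M$ without creating an $F_7^-$-minor. By Theorem~\ref{clique} and Lemma~\ref{spanning}, the saturation is $h_{t+1}$-framed, so Lemma~\ref{improve} applies to it.

Write a vector in the span of a clique as a combination of the vertices, with coefficients summing to zero. If four or more coefficients are non-zero, we can identify vertices with equal coefficients until the non-zero ones are $1,1,-1,-1$. Such a vector and $M(K_4)$ form $F_7^-$. So there is no such vector in any minor. By the last part of Lemma~\ref{improve}, some clique is spanning. Every element outside this clique is, up to sign, a sum of three vertices.

If two of these triples share at most one vertex, contract an edge if necessary so that they are $\{a,b,v\}$ and $\{c,d,v\}$. Contracting the second turns the first into $a+b-c-d$; a contradiction. So any two triples share two vertices. If no vertex lies in all of them, they are the four triples of a set $\{a,b,c,d\}$. Taking $a=0$, the vectors $b\pm c$, $b\pm d$, $c\pm d$ and $b$ then form $F_7^-$. Hence some vertex lies in every triple. Taking it to be $0$ makes every element $2$-sparse over the star, so $M$ is signed-graphic.
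\end{proof}

\end{document}
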